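\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\W}{{\mathbf W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Wolff potentials with a time lag]{Wolff potentials with a time lag and nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two-sided pointwise bounds for nonnegative supersolutions of Trudinger's doubly nonlinear equation and of the evolutionary $p$-Laplace equation in terms of their Riesz measures. Here $p>2$, and the coefficients are only measurable. The bounds are given by a parabolic Wolff potential with a time lag. They are a parabolic counterpart of the Kilpel\"ainen--Mal\'y theorem and a nonlinear counterpart of Aronson's estimates. As an application, we obtain a necessary and sufficient Wiener criterion for the evolutionary $p$-Laplace equation in arbitrary bounded open subsets of space-time.
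\end{abstract}

\maketitle

\section{Introduction}

A theorem of Kilpel\"ainen and Mal\'y \cite{KM} determines the size of a nonnegative $p$-superharmonic function $u$ from its Riesz measure $\sigma=-\Delta_pu$. Up to multiplicative constants and a term containing the infimum of $u$, the value $u(x)$ is the Wolff potential
\begin{equation}\label{intro:wolff}
\int_0^{\ell}\left(\frac{\sigma(B(x,r))}{r^{n-p}}\right)^{1/(p-1)}\frac{dr}{r}.
\end{equation}
This takes the place of the Green representation in nonlinear potential theory. Its first application was the necessity of the Wiener criterion.

We study the same question for the parabolic equations modelled on
\begin{equation}\label{intro:eq}
\partial_t(u^q)-\dive(|\nabla u|^{p-2}\nabla u)=\mu,\qquad q\in\{p-1,1\}.
\end{equation}
The choice $q=p-1$ gives the doubly nonlinear equation of Trudinger \cite{Tr}, and $q=1$ gives the evolutionary $p$-Laplace equation. For linear equations the answer is provided by Aronson's Gaussian bounds \cite{Ar} and superposition. For Trudinger's equation, Kinnunen and Saari \cite{KS} used their parabolic Muckenhoupt weights to show that a positive supersolution in $\R^{n+1}$ is comparable to a quotient of powers of two maximal functions with a time lag. The theory of these weights has since been developed much further, see for example \cite{KMy} and \cite{KYY}. However, the measures and the powers in this representation come from an abstract factorization, and it does not tell how $u$ depends on $\mu$.

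Upper bounds in terms of $\mu$ were obtained by Liskevich, Skrypnik and Sobol \cite{LSS} for $q=1$, by B\"ogelein, Duzaar and Gianazza \cite{BDG} for the porous medium equation, and by Sturm \cite{St} for a class of doubly nonlinear equations. For gradient bounds, see \cite{KuMi}. The potentials in these works have no time lag. They count mass that has had no time to arrive at the point in question, and hence the estimates cannot be reversed. We are not aware of an earlier two-sided estimate for \eqref{intro:eq} with $p\ne2$ and a general measure.

In this paper we prove such estimates for $p>2$. Given $z=(x,t)$, we cut the past into the slabs $[t-2\tau,t-\tau]$ with $\tau=2^j$. In each slab we look for the largest ball about $x$ that carries enough mass to be felt at $z$, and we record the corresponding height. The sum of the heights is a potential $P_a\mu(z)$, where $a\ge0$ is a Gaussian decay rate, and $\W_a\mu(z)$ is its homogeneous version (Definition \ref{def:pot}). For a supersolution in $\R^{n+1}$ that vanishes before some time, our main results (Theorems \ref{thm:trud} and \ref{thm:plap}) read
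\begin{align*}
C^{-1}\W_{a_1}\mu\le u^{p-1}\le C\,\W_{a_2}\mu\qquad&\text{if }q=p-1,\\
C^{-1}P_0(\mu/C)\le u\le C P_0(C\mu)\qquad&\text{if }q=1.
\end{align*}
The first estimate has a local form for all nonnegative supersolutions. Both hold under growth conditions alone, and no comparison principle is used. The constants inside the potentials have to differ on the two sides, since the Gaussian decay rate and the speed of propagation depend on the coefficients.

As in the elliptic theory, the two-sided estimate leads to a Wiener criterion. For the heat equation, the regular boundary points of a general open set were characterized by Evans and Gariepy \cite{EG}. For the evolutionary $p$-Laplace equation, Kilpel\"ainen and Lindqvist \cite{KL} settled the lateral boundary of a cylinder. In general sets there is a characterization by families of barriers \cite{BBGP} and a Petrovski\u{\i} criterion \cite{BBG}, but to our knowledge no characterization by capacity was known. Theorem \ref{thm:wiener} gives one for every bounded open subset of $\R^{n+1}$.

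The main difficulty is to keep the time lag in the upper bound. We raise a level step by step as in \cite{KM} and \cite{LSS}. The new feature is that the steps are indexed by time, and that each step controls the mass above the level in a whole range of balls. This control is propagated by estimates in the spirit of DiBenedetto and Herrero \cite{DH}. The lower bound rests on the weak Harnack inequalities of \cite{KK} and \cite{Ku}, and on a level set argument similar to \cite[Lemma 5.1]{KS}. The singular range $1<p<2$ is not treated here.

\section{Notation}

Throughout, $n\ge1$, $p>2$, $p'=p/(p-1)$ and $q\in\{1,p-1\}$. We consider
\begin{equation}\label{eq:main}
\partial_t(u^q)-\dive A(x,t,u,\nabla u)=\mu,
\end{equation}
where $A$ is a Carath\'eodory function with
\[
A(x,t,u,\xi)\cdot\xi\ge C_0|\xi|^p,\qquad |A(x,t,u,\xi)|\le C_1|\xi|^{p-1}.
\]
Unless otherwise indicated, constants, including those implicit in $\lesssim$ and $\eqsim$, depend only on $n,p,C_0,C_1$. The class of equations is invariant under translations and the dilations $(x,t)\mapsto(\rho x,\rho^pt)$. We may multiply $u$ by a positive constant if $q=p-1$, and subtract a constant if $q=1$.

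For $z=(x,t)\in\R^{n+1}$ we write
\begin{align*}
Q(z,r,\tau)&=B(x,r)\times(t-\tau,t+\tau),\\
Q^-(z,r,\tau)&=\overline{B(x,r)}\times[t-2\tau,t-\tau],\\
R(z,\rho)&=Q(z,\rho,\rho^p),\\
R^+(z,\rho)&=B(x,2\rho)\times(t+3\rho^p,t+5\rho^p).
\end{align*}
The point $z$ is omitted when it is the origin, and $B_r=B(0,r)$. We always denote $U=u^q$. Inequalities between functions are understood almost everywhere. Pointwise statements concern the lower semicontinuous regularization
\[
u_*(z)=\lim_{\rho\to0}\essinf_{R(z,\rho)}u.
\]

\section{Parabolic Wolff potentials}

For $a\ge0$ and $s>0$, let
\[
\vartheta_a(s)=s^{1/(p-2)}\exp\bigl(as^{1/(p-1)}\bigr),\qquad \theta=\frac{p}{p+n(p-2)}.
\]
The number $\vartheta_0(r^p/\tau)$ is the height at which the $p$-Laplace diffusion covers the distance $r$ in time $\tau$. In the next definition $\nu$ is any nonnegative increasing set function on compact sets. It will be a measure or a capacity.

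\begin{definition}\label{def:pot}
Fix $a\ge0$ and $z\in\R^{n+1}$. A radius $r>0$ is \emph{admissible} for $\nu$ at the scale $\tau>0$ if
\[
\nu(Q^-(z,r,\tau))\ge r^n\vartheta_a(r^p/\tau).
\]
Let $D_a\nu(z,\tau)$ be the supremum of $\vartheta_a(r^p/\tau)$ over the admissible radii, and zero if there are none. We define
\begin{align*}
P_a\nu(z)&=\sum_{j\in\Z}D_a\nu(z,2^j),\\
\W_a\nu(z)&=\inf\{\lambda>0:P_a(\nu/\lambda)(z)\le1\}.
\end{align*}
\end{definition}

Both potentials increase with $\nu$, and $\W_a(\lambda\nu)=\lambda\W_a\nu$.

\begin{remark}
If $\nu=\sigma\otimes dt$ and $a=0$, then $r$ is admissible precisely when $\vartheta_0(r^p/\tau)^{p-1}\le r^{p-n}\sigma(\overline{B(x,r)})$. Summing geometric series shows that $P_0\nu$ is comparable to \eqref{intro:wolff} with $\ell=\infty$. If $\nu=dx\otimes\sigma$, then $P_a\nu(x,t)\eqsim\sigma((-\infty,t))$. For a point mass, $P_0\nu$ has the height and, up to a constant, the support of the Barenblatt solution, whereas $\W_a\nu$ with $a>0$ has a tail of the form $\exp(-c(|x|^p/t)^{1/(p-1)})$.
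\end{remark}

We need two elementary properties. The second one says that a fixed portion of the potential comes from nested cylinders.

\begin{proposition}\label{prop:pot}
\begin{enumerate}
\item[(i)] If $M\ge1$, then $P_a(\nu/M)\le M^{-\theta}P_a\nu$.
\item[(ii)] Let $K\ge1$, let $J\subset\Z$ be finite, and let $r_j>0$ and $\delta_j=\vartheta_0(2^{-j}r_j^p)$ for $j\in J$. There is $J'\subset J$ such that $\sum_{J}\delta_j\lesssim_K\sum_{J'}\delta_j$ and
\[
Kr_i\le r_j,\qquad K2^i\le 2^j/4\qquad\text{for all }i<j\text{ in }J'.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r$ be admissible for $\nu/M$, and increase it to $r'$ so that $r^n\vartheta_a(r^p/\tau)$ is multiplied by $M$. Then $r'$ is admissible for $\nu$. If $\vartheta_a(r^p/\tau)$ has been multiplied by $b$, then $b\ge(r'/r)^{p/(p-2)}$. Hence $M=b(r'/r)^n\le b^{1/\theta}$, which proves (i).

For (ii), take an integer $N$ with $2^N\ge4K$ and $K^p2^{-N}\le4^{2-p}$. Losing a factor $N$, we may assume that $J$ lies in one residue class modulo $N$. Discard every $j$ for which there is $i=j-kN\in J$ with $k\ge1$ and $Kr_i>r_j$. For such a pair $\delta_j\le4^{-k}\delta_i$, so at most one third of the sum is discarded.
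\end{proof}

\section{Supersolutions}

A nonnegative $u\in L^p_{\rm loc}(W^{1,p}_{\rm loc})$ is a \emph{weak supersolution} if the left side of \eqref{eq:main} is a nonnegative distribution. We use a larger class, which also contains the fundamental solutions.

\begin{definition}
A nonnegative $u\in L^{p-1+1/n}_{\rm loc}$ is a \emph{supersolution} if $\min\{u,k\}$ is a weak supersolution for every $k>0$ and the gradient, defined through these truncations, belongs to $L^{p-1}_{\rm loc}$. Then \eqref{eq:main} defines a nonnegative Radon measure $\mu$, the \emph{Riesz measure} of $u$.
\end{definition}

In a given cylinder, we call a time \emph{good} if it is a Lebesgue point of $t\mapsto U(\cdot,t)\in L^1_{\rm loc}$ and $\mu$ does not charge the corresponding time slice. Almost every time is good. Integrals over slices, and their suprema, are taken at good times only.

We shall use two known weak Harnack inequalities. In both, $K_0\ge3$ is a constant.

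\smallskip
\noindent\textbf{(H1)} (\cite{Ku}, see also \cite[Chapter 5]{DGV}.) \emph{Let $q=1$, let $w$ be a weak supersolution in an open set $\Omega$, and let $B=B(y,\rho)$. There are constants $c_0,c_1>0$ such that the following holds for almost every $s$. If the mean of $w(\cdot,s)$ over $B$ is $N>0$, if $T=c_1N^{2-p}\rho^p$, and if $\overline{K_0B}\times[s,s+K_0T]\subset\Omega$, then $w\ge c_0N$ in $B\times(s+T/2,s+T)$.}

\smallskip
\noindent\textbf{(H2)} (\cite{Tr}, \cite[Theorem 7.1]{KK}; see \cite{IMM} for the removal of a positive lower bound.) \emph{Let $q=p-1$. There is $\alpha>0$ such that every weak supersolution in $R(z,K_0\rho)$ satisfies}
\[
\Bigl(\rho^{-n-p}\int_{Q(z,2\rho,2\rho^p)}U^{1+\alpha}\Bigr)^{1/(1+\alpha)}\lesssim\essinf_{R^+(z,\rho)}U.
\]

By truncation, (H2) holds for all supersolutions. We fix $\alpha\le1/(2p(n+1))$ for which it is valid, and put
\[
\gamma=(1+\alpha)(p-1),\qquad\gamma^*=p-1-\alpha+\frac1{n+1}.
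\]
Then $\gamma<\gamma^*<p-1+1/n$.

\subsection{Energy estimates}
Let $g\ge0$ be a nonincreasing Lipschitz function on $[0,\infty)$, and let $G'(s)=g(s^{1/q})$. Every supersolution satisfies
\begin{equation}\label{eq:renorm}
\partial_tG(U)-\dive(g(u)A)+g'(u)A\cdot\nabla u\ge0
\end{equation}
in distributions, where $A=A(x,t,u,\nabla u)$. Indeed, for a weak supersolution and $0\le\phi\in C_0^\infty$, test with $h^{-1}\int_t^{t+h}g(u)\phi\,ds$, use the concavity inequality
\[
g(u(t))\bigl(U(t)-U(t-h)\bigr)\le G(U(t))-G(U(t-h)),
\]
and let $h\to0$. The general case follows from the truncations by dominated and monotone convergence.

Given a level $L=l^q\ge0$ and $\omega>0$, we write
\[
V=(U-L)_+,\qquad f=1+\frac{(u-l)_+}{\omega},\qquad\delta=(l+\omega)^q-l^q.
\]
Either one of $\omega$ and $\delta$ determines the other. For $s\ge1$ we have $s\delta\le(l+s\omega)^q-l^q\le s^q\delta$. Consequently
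\begin{equation}\label{eq:fV}
f-2\le V/\delta\le f^{p-1}.
\end{equation}
The test function in the next lemma is the usual one for measure data, compare with \cite{BG} and \cite{KM}.

\begin{lemma}\label{lem:cacc}
Let $u$ be a supersolution in a neighborhood of $\overline B\times[t_1,t_2]$, where $t_1<t_2$ are good, and let $0\le\zeta\in C_0^\infty(B)$. With integrals over $B\times(t_1,t_2)$, set
\[
X=\omega^{p-1}\int f^{-1-\alpha}|\nabla f|^p\zeta^p,\quad Y=\omega^{p-1}\int f^\gamma|\nabla\zeta|^p,\quad\mu_\zeta=\int\zeta^p\,d\mu,
\]
and let $m(t)=\int_BV(x,t)\zeta^p\,dx$.
\begin{enumerate}
\item[(i)] We have $X\lesssim m(t_1)+\mu_\zeta+Y$ and
\[
m(t_2)\le m(t_1)+\mu_\zeta+CX^{1/p'}Y^{1/p}.
\]
\item[(ii)] If $U\ge L$, then $X+m(t_1)+\mu_\zeta\lesssim m(t_2)+Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flux $\int_{\{u>l\}}|A||\nabla\zeta^p|$ is finite, and by H\"older's inequality it is at most $CX^{1/p'}Y^{1/p}$. Take $g(u)=f^{-\alpha}$ and $G(L)=0$. Then $H=U-L-G(U)$ satisfies $0\le H\le V$. Subtracting \eqref{eq:renorm} from \eqref{eq:main} gives
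\[
\partial_tH-\dive((1-f^{-\alpha})A)+\alpha C_0\omega^{p-1}f^{-1-\alpha}|\nabla f|^p\le\mu.
\]
Testing with $\zeta^p$ shows that $X$ is finite, and Young's inequality gives the first estimate. Letting $\omega\to0$ in the displayed inequality, we get $\partial_tV-\dive(1_{\{u>l\}}A)\le\mu$. This gives the second estimate.

If $U\ge L$, then $0\le G(U)\le V$, and $A$ vanishes almost everywhere outside $\{u>l\}$. Testing \eqref{eq:renorm} with $\zeta^p$ gives $X\lesssim m(t_2)+Y$. Testing \eqref{eq:main} gives $m(t_1)+\mu_\zeta\le m(t_2)+CX^{1/p'}Y^{1/p}$.
\end{proof}

The time scale associated with the radius $r$ and the excess $\delta$ is $T=\delta\omega^{1-p}r^p$. If $q=1$, then $T=\delta^{2-p}r^p$. If $q=p-1$ and $L\ge1$, then $\delta\ge\max\{\omega,\omega^{p-1}\}$, so that
\begin{equation}\label{eq:T}
T\ge\max\{1,\delta^{2-p}\}r^p.
\end{equation}
If in addition $L\le2$ and $\delta\lesssim1$, then $T\eqsim\delta^{2-p}r^p$.

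\begin{lemma}\label{lem:local}
Let $u$ be a supersolution in a neighborhood of $\overline{B_{2r}}\times I$, where $I=[t_1,t_2]$ has good endpoints and length $hT$ with $h\le1$. Assume that $\sup_I\int_{B_{2r}}V\le\delta r^n$, and that either $\mu(B_{2r}\times I)\le\delta r^n$ or $U\ge L$. Then
\begin{equation}\label{eq:smooth}
\int_{B_r\times I}f^\gamma\lesssim r^nT,\qquad\frac1r\int_{B_r\times I}|\nabla(u-l)_+|^{p-1}\lesssim\delta r^n,
\end{equation}
and, with a constant $\beta>0$,
\begin{equation}\label{eq:mass}
\int_{B_r}V(\cdot,t_2)\le\int_{B_{2r}}V(\cdot,t_1)+\mu(B_{2r}\times I)+Ch^\beta\delta r^n.
\end{equation}
\end{lemma}

\begin{proof}
We measure space in units of $r$, time in units of $T$, and the quantities $X,Y,m,\mu_\zeta$ in units of $\delta r^n=\omega^{p-1}r^{n-p}T$. This removes the factor $\omega^{p-1}$ from $X$ and $Y$. Let $\zeta=\eta^k$, where $\eta\in C_0^\infty(B_2)$, $0\le\eta\le1$, $\eta=1$ on $B_1$, and $k$ is an integer with $1-1/k\ge\gamma/\gamma^*$. In both cases Lemma \ref{lem:cacc} gives $X\lesssim1+Y$.

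By \eqref{eq:fV} we have $\sup_I\int_{B_2}f\lesssim1$. Let $\phi=f^{(p-1-\alpha)/p}\zeta$. On almost every slice, the inequalities of H\"older and Sobolev give
\[
\int f^{\gamma^*}\zeta^p\le\Bigl(\int\phi^{p(n+1)/n}\Bigr)^{n/(n+1)}\Bigl(\int_{B_2}f\Bigr)^{1/(n+1)}\lesssim\int|\nabla\phi|^p.
\]
Thus $Z=\int_{B_2\times I}f^{\gamma^*}\zeta^p\lesssim X+Y\lesssim1+Y<\infty$. Since $|\nabla\zeta|\lesssim\zeta^{\gamma/\gamma^*}$, we also have $Y\lesssim Z^{\gamma/\gamma^*}h^{1-\gamma/\gamma^*}$. It follows that $X+Z\lesssim1$ and $Y\lesssim h^{1-\gamma/\gamma^*}$. Now \eqref{eq:smooth} follows from H\"older's inequality, and \eqref{eq:mass} from Lemma \ref{lem:cacc}(i).
\end{proof}

By subdivision, \eqref{eq:smooth} remains valid on intervals of length $\lesssim T$.

\subsection{Consequences of the weak Harnack inequalities}
The next two lemmas show that a supersolution that is small at a later time cannot have carried much mass earlier.

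\begin{lemma}\label{lem:small}
There are constants $c,K$ with the following property. Let $q=1$ and $\delta=\vartheta_0(r^p/\tau)$, and let $w$ be a supersolution in $Q(Kr,K\tau)$ with Riesz measure $\mu$ and $\essinf_{Q(r,\tau/4)}w<c\delta$. Then, with $I=(-3\tau,-\tau/2)$,
\begin{gather*}
\sup_I\int_{B_{4r}}w+\mu(B_{4r}\times I)+\frac1r\int_{B_{4r}\times I}|\nabla w|^{p-1}\lesssim\delta r^n,\\
\int_{B_{4r}\times I}(w/\delta)^\gamma\lesssim r^n\tau.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\rho=16r$. Suppose that the mean of $w$ over $B_\rho$ exceeds $M\delta$ on a subset of $I$ of positive measure. The same is then true of a truncation of $w$. If $M$ is large, the waiting time in (H1) is at most $\tau/8$. Hence $w\ge c_0M\delta$ in $B_\rho\times J$ for some interval $J\subset(-3\tau,-3\tau/8)$.

Apply (H1) again, at a time in $J$, to $\min\{w,N\}$ for the five values of $N$ whose waiting times are $\tau/4,\tau/2,\tau,2\tau,4\tau$. They are comparable to $\delta$, and so they are below $c_0M\delta$ if $M$ is large. We obtain $w\ge c\delta$ in $Q(r,\tau/4)$, contrary to the assumption. Thus $\sup_I\int_{B_{16r}}w\lesssim\delta r^n$. The other estimates follow from \eqref{eq:smooth} with $L=0$ and the radius $8r$, and from Lemma \ref{lem:cacc}(ii).
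\end{proof}

\begin{lemma}\label{lem:gauss}
Let $q=p-1$. A supersolution in $R(z,K_0\rho)$, where $z=(x,t)$, satisfies
\begin{equation}\label{eq:slice}
\mu(R(z,\rho))+\sup_{|s-t|<\rho^p}\int_{B(x,\rho)}U(\cdot,s)\lesssim\rho^n\essinf_{R^+(z,\rho)}U.
\end{equation}
Moreover, there are $a_1\ge1$ and $K$ such that a supersolution in $Q(r+K\tau^{1/p},K\tau)$ satisfies
\begin{equation}\label{eq:gauss}
\mu(Q^-(r,\tau))+\sup_{[-2\tau,-\tau]}\int_{B_r}U\lesssim\tau^{n/p}e^{a_1(r^p/\tau)^{1/(p-1)}}\essinf_{Q(r,\tau/4)}U.
\end{equation}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:cacc}(ii) with $L=0$, any $\omega$ with $\omega^{p-1}>\essinf_{R^+(z,\rho)}U$, and a cutoff function between $B(x,\rho)$ and $B(x,2\rho)$. By (H2) we can choose $t_2\in(t+\rho^p,t+2\rho^p)$ such that $m(t_2)+Y\lesssim\omega^{p-1}\rho^n$. This proves \eqref{eq:slice}.

Let $k$ be the least positive integer with $k^{p-1}\ge2^{p+3}r^p/\tau$. Join $z_0\in Q^-(r,\tau)$ to $z_k\in Q(r,\tau/4)$ by equally spaced points $z_i$ on a segment, and denote the time step by $4\rho^p$. Then $\rho^p\eqsim\tau/k$ and $2r\le k\rho$, so that $R(z_{i+1},\rho)\subset R^+(z_i,\rho)$. By (H2), the essential infimum of $U$ over $R(z_i,\rho)$ is at most $C$ times that over $R(z_{i+1},\rho)$. Hence the left side of \eqref{eq:slice} at $z_0$ is at most $C^k\rho^nU_*(z_k)$. We can cover $Q^-(r,\tau)$ by $Ck^{n+1}$ such cylinders $R(z_0,\rho)$. Summing, and taking the infimum over $z_k$, gives \eqref{eq:gauss}.
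\end{proof}

\section{Lower bounds}

The basic step is that a cylinder with enough mass raises the infimum by its intrinsic height.

\begin{lemma}\label{lem:growth}
There are positive constants $c,\delta_0,K,M$ with the following property. Let $\delta=\vartheta_0(r^p/\tau)$, and let $u$ be a supersolution in $Q(Kr,K\tau)$ such that $U\ge L$ and
\[
\mu(Q^-(r,\tau))\ge M\delta r^n.
\]
If $q=p-1$, assume that $L=1$ and $\delta\le\delta_0$. Then $U\ge L+c\delta$ in $Q(r,\tau/4)$.
\end{lemma}

\begin{proof}
For $q=1$ this is Lemma \ref{lem:small} applied to $u-L$. Let $q=p-1$ and $\delta_0\le1$, and suppose that the conclusion fails. The function $w=\min\{U,2\}-1$ is a weak supersolution of an equation with $q=1$ and comparable structure constants, because $s\mapsto s^{p-1}$ is bi-Lipschitz on $[1,2]$. Hence Lemma \ref{lem:small} applies to $w$. We have to recover the part of $U$ lost in the truncation.

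Let
\[
E=B_{2r}\times(-\tfrac52\tau,-\tfrac34\tau),\qquad E'=B_{4r}\times(-3\tau,-\tfrac12\tau),
\]
and $\rho_0=r/(2K_0)$. As $r^p\le\tau$, we have $R(z,K_0\rho_0)\subset E'$ for $z\in E$. Call $R(z,\rho)$, with $z\in E$ and $\rho\le\rho_0$, heavy if the mean of $U^{1+\alpha}$ over it exceeds $N^{1+\alpha}$. By (H2) we can fix the constant $N\ge2$ so that $w=1$ in $R^+(z,\rho)$ whenever $R(z,\rho)$ is heavy. The slice estimate of Lemma \ref{lem:small} then gives $\rho^n\lesssim\delta r^n$. Thus every heavy cylinder has $15\rho\le\rho_0$, provided that $\delta_0$ is small.

Almost every $z\in E\cap\{U>N\}$ is the center of a heavy cylinder. Choose one whose radius is more than half of the supremum of the possible radii. Vitali's covering theorem gives a subfamily such that the sets $R(z_i,3\rho_i)$ are disjoint and the sets $R(z_i,15\rho_i)$ cover all these points. The latter sets are not heavy, and $R^+(z_i,\rho_i)\subset R(z_i,3\rho_i)$. Therefore
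\[
\int_{E\cap\{U>N\}}u^\gamma\lesssim\sum_i|R^+(z_i,\rho_i)|\le\int_{E'}w^\gamma.
\]
On $\{U\le N\}$ we have $u-1\le Nw$. With $l=1$ and $\omega=\delta$, Lemma \ref{lem:small} now yields $\int_Ef^\gamma\lesssim r^n\tau$.

Since $V\lesssim\delta f^{p-1}$, there is a good $t_2\in(-\tau,-\frac34\tau)$ with $\int_{B_{2r}}V(\cdot,t_2)\lesssim\delta r^n$. Lemma \ref{lem:cacc}(ii) gives
\[
\mu(Q^-(r,\tau))\lesssim\delta r^n+\delta^{p-1}r^{n-p}\tau=2\delta r^n,
\]
which is a contradiction for large $M$.
\end{proof}

\begin{proposition}\label{prop:lower1}
Let $q=1$. Every supersolution in $\R^{n+1}$ satisfies $P_0(\mu/M)\lesssim u_*$.
\end{proposition}

\begin{proof}
We work at the origin. Take finitely many scales $2^j$ and a radius $r_j$ admissible for $\mu/M$ at each of them. Extract $J'$ by Proposition \ref{prop:pot}(ii). For $i<j$ in $J'$ we have $Q(Kr_i,K2^i)\subset Q(r_j,2^j/4)$. Starting from $u\ge0$ and the largest scale, successive applications of Lemma \ref{lem:growth} give $u_*(0)\ge c\sum_{J'}\delta_j\gtrsim\sum_J\delta_j$.
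\end{proof}

For Trudinger's equation the intrinsic geometry depends on the level already reached, and the cylinders have to be adjusted along the way.

\begin{proposition}\label{prop:lower2}
Let $q=p-1$. There is a constant $K$ such that every supersolution in $R(K\ell)$ satisfies $\W_{a_1}\nu(0)\lesssim U_*(0)$, where $\nu$ is the restriction of $\mu$ to $R(\ell)$. The case $\ell=\infty$ is allowed.
\end{proposition}

\begin{proof}
We first show that there are constants $K_1,M_1$ with the following property. If $\delta=\vartheta_0(r^p/\tau)\le1$, $\lambda>0$, and
\begin{equation}\label{eq:step}
U\ge(1-\delta)^{1/\theta}\lambda\ \text{ in }Q(K_1r,K_1\tau),\qquad\mu(Q^-(r,\tau))\ge M_1\lambda\delta r^n,
\end{equation}
then $U\ge\lambda$ in $Q(r,\tau/4)$.

With $c$ from Lemma \ref{lem:growth}, choose $b\ge1$ such that $cb^{p/(p-2)}\ge2/\theta$. Then choose $\delta_1\in(0,1)$ such that $b^{p/(p-2)}\delta_1\le\delta_0$ and $(1-\delta)^{1/\theta}(1+2\delta/\theta)\ge1$ for $\delta\le\delta_1$. If $\delta\le\delta_1$, we apply Lemma \ref{lem:growth} with the radius $br$ to $U/((1-\delta)^{1/\theta}\lambda)$. If $\delta_1<\delta\le1$, then $\tau\eqsim r^p$, and the claim follows from \eqref{eq:gauss}.

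By homogeneity it suffices to assume $U_*(0)<1$ and to prove that $P_{a_1}(\nu/M_2)(0)\le1$ for a large constant $M_2$. Suppose that this fails. Only the scales $\tau\le\ell^p$ contribute. If $r^p\ge\tau$, then \eqref{eq:gauss} with the radius $\min\{r,\ell\}$ gives $\nu(Q^-(r,\tau))\lesssim r^n\vartheta_{a_1}(r^p/\tau)$. Hence, for large $M_2$, all admissible radii have $r^p<\tau$, and there $\vartheta_0\le\vartheta_{a_1}\le e^{a_1}\vartheta_0$.

Consequently there are finitely many admissible radii, at distinct scales, whose heights $\vartheta_0(r^p/\tau)$ have a sum in $[e^{-a_1},1]$. Proposition \ref{prop:pot}(ii) with $K_1$ leaves us with pairs $(r_i,\tau_i)$, $1\le i\le k$, which we list in decreasing order. Their heights $\delta_i$ and the sums $s_i=\delta_1+\dots+\delta_i$ satisfy
\[
\mu(Q^-(r_i,\tau_i))\ge M_2\delta_ir_i^n,\qquad1\lesssim s_k\le1.
\]
Put
\[
r_i'=s_i^{-(p-2)/p}r_i\ge r_i,\qquad\lambda_i=\frac{M_2}{M_1}s_i^{1/\theta},\qquad\lambda_0=0.
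\]
The height of $(r_i',\tau_i)$ is $\delta_i'=\delta_i/s_i\le1$, and
\[
(1-\delta_i')^{1/\theta}\lambda_i=\lambda_{i-1},\qquad M_1\lambda_i\delta_i'(r_i')^n=M_2\delta_ir_i^n.
\]
Since $s_i$ increases, $Q(K_1r_{i+1}',K_1\tau_{i+1})\subset Q(r_i',\tau_i/4)$. By induction \eqref{eq:step} holds for each triple $(r_i',\tau_i,\lambda_i)$. Thus $U_*(0)\ge\lambda_k\gtrsim M_2$, which is impossible for large $M_2$.
\end{proof}

\section{Upper bounds and the two-sided estimates}

In this section we write
\[
\Theta(r,\tau)=r^n\vartheta_a(r^p/\tau),
\]
where $a=0$ if $q=1$, and $a>0$ is a constant chosen in the next lemma if $q=p-1$. For a fixed radius, this threshold increases as the remaining time $\tau$ decreases. The lemma shows that the increase compensates for the mass that flows in from farther away.

\begin{lemma}\label{lem:prop}
There are constants $a$, $\kappa>0$ and $\Lambda_0\ge2$ with the following property. Let $u$ be a supersolution in a neighborhood of $\overline{B_\ell\times I}$, where $I=[t_1,t_2)$, $t_1$ is good and $|I|\le2\tau$. Let $V=(U-L)_+$, with $L\ge1$ if $q=p-1$, and let $S(r)=\sup_I\int_{B_r}V$. Assume that $S(\ell)\le\kappa\Theta(\ell,\tau)$ and
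\[
\int_{B_r}V(\cdot,t_1)+\mu(B_r\times I)\le\kappa\Theta(r,\tau)\qquad\text{for }r_*\le r\le\ell.
\]
Then $S(r)\le\kappa\Theta(r,\tau/\Lambda_0)$ for $r_*\le r\le\ell$.
\end{lemma}

\begin{proof}
By dilation we may take $\tau=1$. Write $\Phi(r)=\kappa\Theta(r,1/\Lambda_0)$ and $d=\kappa\Theta(2r,1)$. Fix $\Lambda_0=\Lambda_0(n,p)$ so large that, for all $a\ge0$ and $r>0$,
\begin{equation}\label{eq:d}
d\le\tfrac12e^{-ar^{p'}}\Phi(r).
\end{equation}
The claim then holds for $r\ge\ell/2$. By downward induction it suffices to show that $S(2r)\le\Phi(2r)$ implies $S(r)\le\Phi(r)$ when $r_*\le r\le\ell/2$.

\emph{Large radii for $q=p-1$.} Let $k$ be a positive integer and $\rho=r/(k+3)$. A ball $B(y,2\rho)$ is covered by $C_n$ balls $B(y',\rho)$ with $|y'-y|\le2\rho$. Put $\eps=1/(16C_n)$. By \eqref{eq:T}, there is a constant $h_0$ such that the factor $Ch^\beta$ in \eqref{eq:mass} is at most $\eps$ for balls of radius $\rho$ and intervals of length at most $2h_0\rho^p$, whatever $\delta$ is. For $|y|\le2r-\rho$ and $m=0,1,\dots$, let
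\[
s(y,m)=\sup\Bigl\{\int_{B(y,\rho)}V(\cdot,t):t\in I,\ t\le t_1+mh_0\rho^p\Bigr\}.
\]
If $|y|\le r+k\rho$, let $s^*(y,m)$ be the supremum of $s(y',m)$ over $|y'-y|\le2\rho$. For these $y$ and for $m\ge1$, we use \eqref{eq:mass} with $\delta\rho^n=d+C_ns^*(y,m)$, starting from a good time in the preceding time step. It gives
\[
s(y,m)\le C_ns^*(y,m-1)+2d+\eps C_ns^*(y,m).
\]

Let $Z\le S(2r)$ be the supremum of $\eps^m2^{-(|y|-r)_+/\rho}s(y,m)$ over all $y$ and $m$. For the pairs just considered, this expression is at most $2d+8C_n\eps Z=2d+Z/2$. It is at most $d$ if $m=0$, and at most $2^{-k}S(2r)$ if $|y|>r+k\rho$. Hence $Z\le4d+2^{-k}S(2r)$. The interval $I$ is exhausted after at most $1+C(k/r)^p$ steps, and $B_r$ is covered by $Ck^n$ balls of radius $\rho$ centered in it. Thus
\[
S(r)\le Ck^ne^{C(k/r)^p}\bigl(d+2^{-k}S(2r)\bigr).
\]

Take $k=\lceil\eta r^{p'}\rceil$ with $\eta>0$. There is $C_2$, independent of $\eta$, such that
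\[
S(r)\le e^{C_2\eta^pr^{p'}}\bigl(d+2^{-\eta r^{p'}}\Phi(2r)\bigr)\qquad\text{for }r\ge r_1(\eta).
\]
We set $a=C_2\eta^p$. By \eqref{eq:d}, the first term is at most $\Phi(r)/2$. Also $\Phi(2r)\le Ce^{C_3ar^{p'}}\Phi(r)$ with $C_3=C_3(n,p)$. Fix $\eta$ so small that $(1+C_3)C_2\eta^p<\eta\log2$. After increasing $r_1$, the second term is at most $\Phi(r)/2$ as well.

\emph{The remaining radii.} Suppose that $q=1$, or that $q=p-1$ and $r\le r_1$. Then $\Phi(2r)\lesssim\Phi(r)$ and
\[
\delta:=r^{-n}\Phi(2r)\lesssim\kappa r^{p/(p-2)},
\]
with constants independent of $\kappa$. The time scale satisfies $T\ge\delta^{2-p}r^p\gtrsim\kappa^{2-p}$. For small $\kappa$ we may apply \eqref{eq:mass} to obtain
\[
S(r)\le d+C\kappa^{(p-2)\beta}\Phi(2r)\le\Phi(r).\qedhere
\]
\end{proof}

We next iterate over the time scales. At each step Lemma \ref{lem:prop} takes care of the large balls, and the level has to be raised only to clear the innermost one.

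\begin{proposition}\label{prop:upper}
There are constants $M,K_2\ge1$ and $a_2$, with $a_2=0$ if $q=1$ and $a_2>0$ if $q=p-1$, for which the following holds. Let $\tau_0$ be an integer power of $2$, and let $\ell,\sigma>0$. Let $u$ be a supersolution in a neighborhood of $\overline{B_\ell}\times[-2\tau_0,0]$, let $\nu$ be the restriction of $\mu$ to $B_\ell\times(-2\tau_0,0)$, and put
\[
\Sigma=2\sigma+4P_{a_2}(M\nu)(0).
\]
Assume that
\begin{enumerate}
\item[(a)] $\Sigma\le\vartheta_0(2^{-p}\ell^p/\tau_0)$, and also $K_2\Sigma\le1$ if $q=p-1$;
\item[(b)] $\sup_{(-2\tau_0,0)}\int_{B_\ell}U\le\kappa\Theta(\ell,\tau_0)$;
\item[(c)] for some good $t_0\in(-2\tau_0,-\tau_0)$, we have $\int_{B_r}U(\cdot,t_0)\le\frac\kappa2\Theta(r,\tau_0)$ whenever $r\le\ell$ and $\vartheta_0(r^p/\tau_0)\ge\sigma$.
\end{enumerate}
Then $U_*(0)\le L_0+K_2\Sigma$, where $L_0=0$ if $q=1$ and $L_0=1$ if $q=p-1$.
\end{proposition}

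\begin{proof}
Fix $\Lambda=2^N\ge2^{p-2}\Lambda_0$ with $N$ an integer, and let
\[
\tau_j=\Lambda^{-j}\tau_0,\qquad a_2=a\Lambda^{-1/(p-1)},\qquad M=2(N+1)\Lambda^{1/(p-2)}/\kappa.
\]
Starting from $\sigma_0=\sigma$, define
\[
d_j=\sum_{i=0}^ND_{a_2}(M\nu)(0,2^{-i}\tau_j),\qquad\delta_j=\sigma_j+d_j,\qquad\sigma_{j+1}=\delta_j/2.
\]
Let $L_{j+1}=L_j+K_2\delta_j$, and define $r_j$ by $\vartheta_0(r_j^p/\tau_j)=\delta_j$. Then $\sum_j\delta_j\le\Sigma$. By (a) we have $2r_j\le\ell$. If $q=p-1$, then also $\delta_j\le1$ and $1\le L_j\le2$.

Let $r\ge r_j$. Since $\vartheta_0(r^p/\tau_j)>d_j$, this radius is not admissible for $M\nu$ at any of the scales $2^{-i}\tau_j$, $0\le i\le N$. As $\vartheta_{a_2}(\Lambda s)=\Lambda^{1/(p-2)}\vartheta_a(s)$, summation over $i$ gives
\begin{equation}\label{eq:light}
\nu(B_r\times[-2\tau_j,-\tau_{j+1}])\le\tfrac\kappa2\Theta(r,\tau_j).
\end{equation}

We construct good times $t_j\in(-2\tau_j,-\tau_j)$ such that
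\begin{equation}\label{eq:ind}
\int_{B_r}(U(\cdot,t_j)-L_j)_+\le\tfrac\kappa2\Theta(r,\tau_j)\quad\text{if }r\le\ell\text{ and }\vartheta_0(r^p/\tau_j)\ge\sigma_j.
\end{equation}
For $j=0$ this follows from (c). Given $t_j$, let $V=(U-L_j)_+$ and $I_j=[t_j,-\tau_{j+1})$. By (b), \eqref{eq:light} and \eqref{eq:ind}, Lemma \ref{lem:prop} applies with $r_*=r_j$. It gives
\begin{equation}\label{eq:outer}
\sup_{I_j}\int_{B_r}V\le\kappa\Theta(r,\tau_j/\Lambda_0)\le\tfrac\kappa2\Theta(r,\tau_{j+1}),\qquad r_j\le r\le\ell.
\end{equation}
Thus \eqref{eq:ind} holds at the next step for these radii, however $t_{j+1}$ is chosen.

By \eqref{eq:light} and \eqref{eq:outer} with $r=2r_j$, the mass hypotheses of Lemma \ref{lem:local} hold in $B_{2r_j}\times I_j$ with $\delta=C\delta_j$. The corresponding time scale is comparable to $\tau_j$. Hence \eqref{eq:smooth} and \eqref{eq:fV} give
\[
\int_{B_{r_j}\times I_j}(V/\delta_j)^{1+\alpha}\lesssim r_j^n\tau_j.
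\]
We can therefore choose a good $t_{j+1}\in(-2\tau_{j+1},-\tau_{j+1})$ with
\[
\int_{B_{r_j}}(V(\cdot,t_{j+1})-K_2\delta_j)_+\le CK_2^{-\alpha}\delta_jr_j^n,
\]
where $C$ is independent of $K_2$. If $r\le r_j$ and $\vartheta_0(r^p/\tau_{j+1})\ge\delta_j/2$, then $r\gtrsim r_j$, and so $\Theta(r,\tau_{j+1})\gtrsim\delta_jr_j^n$. A large $K_2$ thus gives \eqref{eq:ind} for the remaining radii.

Finally, by \eqref{eq:outer}, the mean of $(U-L_0-K_2\Sigma)_+$ over $B_{r_j}\times I_j$ is at most $C\delta_j$. These cylinders shrink to the origin and $\delta_j\to0$, which proves the claim.
\end{proof}

We can now prove the two main estimates. The first one concerns Trudinger's equation.

\begin{theorem}\label{thm:trud}
Let $p>2$ and $q=p-1$. There are positive constants $a_1,a_2,C,K$, depending only on $n,p,C_0,C_1$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $u$ be a supersolution in $R(z,K\ell)$, and let $\nu$ be the restriction of its Riesz measure to $R(z,\ell)$. Then
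\[
C^{-1}\W_{a_1}\nu(z)\le u_*(z)^{p-1}\le C\,\W_{a_2}\nu(z)+C\essinf_{R^+(z,\ell)}u^{p-1}.
\]
\item[(ii)] Let $u$ be a supersolution in $\R^{n+1}$ that vanishes before some time. Then, for every $z\in\R^{n+1}$,
\[
C^{-1}\W_{a_1}\mu(z)\le u_*(z)^{p-1}\le C\,\W_{a_2}\mu(z).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z=0$. The lower bounds are Proposition \ref{prop:lower2}. By homogeneity, the upper bound in (i) follows if we show that $U_*(0)\le2$ whenever
\[
\W_{a_2}\nu(0)+\essinf_{R^+(\ell)}U<\eps,
\]
where $\eps$ is a small constant. Proposition \ref{prop:pot}(i) then gives $P_{a_2}(M\nu)(0)\le(M\eps)^\theta$, and \eqref{eq:slice} gives $\sup_{|t|<\ell^p}\int_{B_\ell}U\lesssim\eps\ell^n$. Take a power of two $\tau_0\in(\ell^p/4,\ell^p/2]$. Choosing first $\sigma$ and then $\eps$ small, we obtain (a), (b) and (c) of Proposition \ref{prop:upper}.

For (ii), assume that $\W_{a_2}\mu(0)<\eps$, with the same $\sigma$ and $\eps$. Take $\tau_0$ so large that $u=0$ for $t<-\tau_0$. Then (c) is trivial, and (a) holds for large $\ell$. Choose $\tau\ge2\tau_0$ with $a_1\tau^{-1/(p-1)}\le a\tau_0^{-1/(p-1)}$. The estimate \eqref{eq:gauss}, centered at $(0,\tau)$, gives
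\[
\sup_{(-2\tau_0,0)}\int_{B_\ell}U\le C(u,\tau)\,e^{a(\ell^p/\tau_0)^{1/(p-1)}},\qquad\ell\ge1.
\]
Hence (b) also holds for large $\ell$, and $U_*(0)\le2$.
\end{proof}

\begin{theorem}\label{thm:plap}
Let $p>2$ and $q=1$, and let $u$ be a supersolution in $\R^{n+1}$ that vanishes before some time. Then, for every $z\in\R^{n+1}$,
\[
C^{-1}P_0(\mu/C)(z)\le u_*(z)\le CP_0(C\mu)(z),
\]
where $C$ depends only on $n,p,C_0,C_1$.
\end{theorem}

\begin{proof}
The lower bound is Proposition \ref{prop:lower1}. For the upper bound, let $z=0$ and assume that $P_0(M\mu)(0)<\infty$. Choose $\tau_0$ as in the proof of Theorem \ref{thm:trud}(ii). For any $\sigma>0$, the conditions (a) and (c) hold when $\ell$ is large. Fix $\tau\ge\tau_0$. For large $\ell$, Lemma \ref{lem:small} applies at the point $(0,\tau)$ with $r=\ell$, since $\vartheta_0(\ell^p/\tau)\to\infty$. It gives
\[
\sup_{(-2\tau_0,0)}\int_{B_\ell}u\lesssim(\tau_0/\tau)^{1/(p-2)}\Theta(\ell,\tau_0).
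\]
This is (b) if $\tau$ was chosen large enough. Apply Proposition \ref{prop:upper} and let $\sigma\to0$.
\end{proof}

\section{The Wiener criterion}

In this section $q=1$ and $A=|\nabla u|^{p-2}\nabla u$. Continuous weak solutions of the homogeneous equation are called $p$-parabolic. We recall the setting of \cite{KL} and \cite{BBGP}. Let $\Omega\subset\R^{n+1}$ be bounded and open, and let $\varphi\in C(\partial\Omega)$. The upper Perron solution $\overline H\varphi$ is the infimum of the $p$-superparabolic functions in $\Omega$ that are bounded below and have lower limit at least $\varphi$ at every point of $\partial\Omega$. Continuous weak supersolutions are $p$-superparabolic, and $-\overline H(-\varphi)\le\overline H\varphi$. A point $z\in\partial\Omega$ is \emph{regular} if $\overline H\varphi$ has the limit $\varphi(z)$ at $z$ for every $\varphi\in C(\partial\Omega)$.

\subsection{Capacity}
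For a compact set $E\subset\R^{n+1}$, let
\begin{equation}\label{eq:cap}
\capa(E)=\inf\int_{\R^{n+1}}\bigl(|\nabla\phi|^p+|F|^{p'}+|\partial_t\phi-\dive F|\bigr).
\end{equation}
The infimum is over all $\phi\in C_0^\infty(\R^{n+1})$ with $1_E\le\phi\le1$ and all $F\in C_0^\infty(\R^{n+1};\R^n)$. This is a variant of the parabolic capacities of \cite{DPP}, \cite{KKKP} and \cite{AKP}, and the next lemma is close in spirit to the comparisons in \cite{AKP}. Taking $F=0$ shows that
\begin{equation}\label{eq:capcyl}
\capa(Q^-(r,\tau))\lesssim r^n+r^{n-p}\tau.
\end{equation}

\begin{lemma}\label{lem:cap}
Let $0<\lambda\le1$, and let $E$ be compact.
\begin{enumerate}
\item[(i)] If $u$ is a weak supersolution in $\R^{n+1}$ with $0\le u\le\lambda$, then $\mu(E)\lesssim\lambda^{1/(p-1)}\capa(E)$.
\item[(ii)] Let $w$ be as in Lemma \ref{lem:small}. If $w$ is continuous, $E\subset Q^-(r,\tau)$ and $w\ge\lambda$ on $E$, then $\capa(E)\le C_\lambda\delta r^n$.
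\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi,F$ be as in \eqref{eq:cap}, denote the integral there by $\mathcal C$, and put $X=\int|\nabla u|^p\phi^p$. Write $\partial_t\phi=(\partial_t\phi-\dive F)+\dive F$ and integrate the last term by parts. For $G\in C^1([0,\lambda])$ this gives
\[
\Bigl|\int G(u)\,\partial_t\phi^p\Bigr|\lesssim\|G\|_\infty\mathcal C+\|G'\|_\infty\mathcal C^{1/p'}X^{1/p}.
\]
Testing \eqref{eq:renorm}, for $g(u)=(\lambda-u)_+$ and $G(0)=0$, with $\phi^p$, we get
\[
X\lesssim\lambda^2\mathcal C+\lambda\mathcal C^{1/p'}X^{1/p}+\lambda\mathcal C^{1/p}X^{1/p'}.
\]
Hence $X\lesssim\lambda^{p'}\mathcal C$. Testing \eqref{eq:main} with $\phi^p$ now gives
\[
\mu(E)\lesssim\lambda\mathcal C+\mathcal C^{1/p'}X^{1/p}+\mathcal C^{1/p}X^{1/p'}\lesssim\lambda^{1/(p-1)}\mathcal C.
\]

For (ii), replace $w$ by $\min\{w,\lambda\}$. Let $\zeta\in C_0^\infty(B_{4r}\times(-3\tau,-\tau/2))$ equal one on $Q^-(r,\tau)$, with $0\le\zeta\le1$, $|\nabla\zeta|\lesssim1/r$ and $|\partial_t\zeta|\lesssim1/\tau$. By \eqref{eq:renorm} with $g(w)=(1-w)_+$ and Lemma \ref{lem:small},
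\[
\int|\nabla w|^p\zeta\lesssim\int\bigl(w|\partial_t\zeta|+|\nabla w|^{p-1}|\nabla\zeta|\bigr)\lesssim\delta r^n.
\]
The same lemma gives $\int\zeta\,d\mu+\int w^{p-1}|\nabla\zeta|^p\lesssim\delta r^n$.

Let $\chi$ be smooth with $0\le\chi\le1$, $\chi(0)=0$ and $\chi=1$ on $[\lambda/2,\infty)$. With the subscript $\eps$ denoting mollification in space and time, take $\phi=\chi(w_\eps)\zeta$ and $F=\chi'(w_\eps)\zeta A_\eps$. Then $\phi=1$ on $E$ for small $\eps$, and
\[
\partial_t\phi-\dive F=\chi'(w_\eps)\zeta\mu_\eps+\chi(w_\eps)\partial_t\zeta-A_\eps\cdot\nabla(\chi'(w_\eps)\zeta).
\]
Since $\chi(w)\le\min\{1,C_\lambda w\}$, the preceding bounds show that the upper limit of the integral in \eqref{eq:cap}, as $\eps\to0$, is at most $C_\lambda\delta r^n$.
\end{proof}

\subsection{Regular boundary points}
Given $z\in\partial\Omega$, $\eps>0$ and $j\ge0$, let
\[
\delta_j(\eps)=\sup\bigl\{\delta>0:\ \eps\capa\bigl(Q^-(z,r,2^{-j})\setminus\Omega\bigr)\ge\delta r^n,\ r^p=2^{-j}\delta^{p-2}\bigr\},
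\]
with $\sup\varnothing=0$. Thus $\delta_j(\eps)=D_0(\eps\nu)(z,2^{-j})$, where $\nu(E)=\capa(E\setminus\Omega)$.

\begin{theorem}\label{thm:wiener}
Let $p>2$, and let $\Omega\subset\R^{n+1}$ be a bounded open set. A point $z\in\partial\Omega$ is regular for $\partial_tu=\dive(|\nabla u|^{p-2}\nabla u)$ if and only if
\[
\sum_{j=0}^\infty\delta_j(\eps)=\infty\qquad\text{for every }\eps>0.
\]
\end{theorem}

\begin{proof}
Let $z=0$. For $\lambda>0$ and $0<\rho\le1$, put $\Gamma=\overline{R(\rho)}\setminus\Omega$ and $\nu_\rho(E)=\capa(E\cap\Gamma)$. We first construct the balayage of $\lambda1_\Gamma$, as in \cite{KKKP}.

Fix a Barenblatt solution $\mathcal B$, extended by zero before its starting time, with $\mathcal B\ge\lambda$ on $R(2)$. It is $p$-superparabolic, its support is bounded up to any given time, and $\{\mathcal B>\lambda/2\}$ is bounded. Let $\mathcal B_\rho(x,t)=\mathcal B(x/\rho,t/\rho^p)$. Take continuous functions $\psi_i\le\lambda$ that decrease to $\lambda1_\Gamma$ and whose supports lie in $R(2\rho)$ and shrink to $\Gamma$.

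By \cite{KKS}, in a cylinder containing $\overline{R(2)}$ the smallest $p$-superparabolic majorant $u_i$ of $\psi_i$ is a continuous weak supersolution. By Poisson modification it is $p$-parabolic outside the support of $\psi_i$. By minimality the sequence decreases and $u_i\le\min\{\lambda,\mathcal B_\rho\}$. Fix $T>2^p$ with $\overline\Omega\subset\{t<T\}$. If the cylinder is large enough, $u_i$ extends by zero to $\R^n\times(-\infty,T]$. We set $u_i=\lambda$ for $t>T$, which gives a weak supersolution in $\R^{n+1}$.

A bounded pointwise limit of weak supersolutions is a weak supersolution \cite{KKP}, and bounded families of $p$-parabolic functions are locally equicontinuous \cite{DB}. Hence $u=\lim u_i$ is a weak supersolution in $\R^{n+1}$, and it is $p$-parabolic in $\{t<T\}\setminus\Gamma$. It vanishes before some time, and $u=\lambda$ on $\Gamma$.

\emph{Necessity.} Suppose that the series converges for some $\eps$. Let $C$ be the constant of Theorem \ref{thm:plap}. In $\{t<T\}$ the Riesz measure $\mu$ of $u$ is carried by $\Gamma$. By Lemma \ref{lem:cap}(i), we can fix $\lambda$, independently of $\rho$, so that $C\mu(E)\le\eps\nu_\rho(E)$ for all compact $E\subset\{t<0\}$. Theorem \ref{thm:plap} gives
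\[
u_*(0)\le CP_0(\eps\nu_\rho)(0)\le C\sum_{2^{-j}\le\rho^p}\delta_j(\eps)<\lambda/2
\]
when $\rho$ is small. Thus there are points arbitrarily close to the origin at which $u<\lambda/2$. They lie in $\Omega$, since $u=\lambda$ on $\Gamma$. Take $\varphi\in C(\partial\Omega)$ with $0\le\varphi\le\lambda1_\Gamma$ and $\varphi(0)=\lambda$. Then $\overline H\varphi\le u_i$ for every $i$, so $\overline H\varphi\le u$. Hence the origin is irregular.

\emph{Sufficiency.} Suppose that the series diverges for every $\eps$. We claim that $u_*(0)=\lambda$ for all $\lambda$ and $\rho$. Otherwise $\lambda_0=\min\{1,\lambda-u_*(0)\}>0$. Choose $\eps<1/C_{\lambda_0}$, with the constant of Lemma \ref{lem:cap}(ii). By \eqref{eq:capcyl}, we may also take $\eps$ so small that every radius admissible for $\eps\nu$ at the scale $\tau$ satisfies $r^p\le\tau$. Then $\delta_j(\eps)\le1$. Moreover, for small $\tau$ and admissible $r$, the cylinder $Q(Kr,K\tau)$ is contained in $R(\rho)$.

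Suppose that $u\ge L\ge0$ in such a cylinder. Then $L\le u_*(0)$. Hence $w=u_i-L$ is a continuous supersolution there, and $w\ge\lambda_0$ on $E=Q^-(r,\tau)\setminus\Omega$. With $\delta=\vartheta_0(r^p/\tau)$, admissibility gives $\capa(E)>C_{\lambda_0}\delta r^n$. Lemma \ref{lem:cap}(ii) therefore forces $u_i\ge L+c\delta$ in $Q(r,\tau/4)$, and the same follows for $u$. The proof of Proposition \ref{prop:lower1} now shows that a tail of $\sum_j\delta_j(\eps)$ is at most $Cu_*(0)$. This contradiction proves the claim.

Let $\varphi\in C(\partial\Omega)$. We may assume that $\varphi(0)=0$, and we choose $\lambda$ with $|\varphi|\le\lambda/2$. Given $\eta>0$, take a closed neighborhood $N$ of the origin such that $\varphi\le\eta$ on $N\cap\partial\Omega$. Choose $\rho$ so small that $\mathcal B_\rho\le\lambda/2$ outside $N$. The function $\eta+\lambda-u$ is $p$-parabolic in $\Omega$. It is at least $\eta$ in $\Omega$ and at least $\lambda/2$ in $\Omega\setminus N$. Hence it majorizes $\overline H\varphi$. Since $u$ is continuous in $\Omega$ and $u_*(0)=\lambda$, the upper limit of $\overline H\varphi$ at the origin is at most $\eta$. Letting $\eta\to0$ and applying the result also to $-\varphi$, we conclude that the origin is regular.
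\end{proof}

\begin{remark}
We give two examples at the origin, in which $\eps$ is small and so only radii with $r^p\le\tau$ matter.

If, near the origin, $\Omega$ contains the set $\{t<0,\ |x|<b(-t)^{1/p}\}$ for some $b>0$, then \eqref{eq:capcyl} shows that $\delta_j(\eps)=0$ for small $\eps$ and large $j$. This recovers the irregularity in the Petrovski\u{\i} criterion of \cite{BBG} for $p>2$.

Next let $2<p<n$, and suppose that near the origin the complement of $\Omega$ is a closed Euclidean ball of $\R^{n+1}$ with its north pole at the origin. Its part in the slab $[-2\tau,-\tau]$ has spatial radius at most $C\tau^{1/2}$, and hence capacity at most $C\tau^{1+(n-p)/2}$. Since $\delta r^n=\delta^{1/\theta}\tau^{n/p}$, we get
\[
\delta_j(\eps)\le C2^{-j\theta(n-p)(1/2-1/p)}.
\]
Thus the north pole is irregular, although it satisfies an exterior ball condition.
\end{remark}

\begin{thebibliography}{99}

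\bibitem{Ar} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{AKP} B. Avelin, T. Kuusi and M. Parviainen, \emph{Variational parabolic capacity}, Discrete Contin. Dyn. Syst. 35 (2015), 5665--5688.

\bibitem{BBG} A. Bj\"orn, J. Bj\"orn and U. Gianazza, \emph{The Petrovski\u{\i} criterion and barriers for degenerate and singular $p$-parabolic equations}, Math. Ann. 368 (2017), 885--904.

\bibitem{BBGP} A. Bj\"orn, J. Bj\"orn, U. Gianazza and M. Parviainen, \emph{Boundary regularity for degenerate and singular parabolic equations}, Calc. Var. Partial Differential Equations 52 (2015), 797--827.

\bibitem{BG} L. Boccardo and T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{BDG} V. B\"ogelein, F. Duzaar and U. Gianazza, \emph{Porous medium type equations with measure data and potential estimates}, SIAM J. Math. Anal. 45 (2013), 3283--3330.

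\bibitem{DB} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, 1993.

\bibitem{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Harnack's inequality for degenerate and singular parabolic equations}, Springer, 2012.

\bibitem{DH} E. DiBenedetto and M. A. Herrero, \emph{On the Cauchy problem and initial traces for a degenerate parabolic equation}, Trans. Amer. Math. Soc. 314 (1989), 187--224.

\bibitem{DPP} J. Droniou, A. Porretta and A. Prignet, \emph{Parabolic capacity and soft measures for nonlinear equations}, Potential Anal. 19 (2003), 99--161.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Wiener's criterion for the heat equation}, Arch. Rational Mech. Anal. 78 (1982), 293--314.

\bibitem{IMM} P.-A. Ivert, N. Marola and M. Masson, \emph{Energy estimates for variational minimizers of a parabolic doubly nonlinear equation on metric measure spaces}, Ann. Acad. Sci. Fenn. Math. 39 (2014), 711--719.

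\bibitem{KL} T. Kilpel\"ainen and P. Lindqvist, \emph{On the Dirichlet boundary value problem for a degenerate parabolic equation}, SIAM J. Math. Anal. 27 (1996), 661--683.

\bibitem{KM} T. Kilpel\"ainen and J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.

\bibitem{KKKP} J. Kinnunen, R. Korte, T. Kuusi and M. Parviainen, \emph{Nonlinear parabolic capacity and polar sets of superparabolic functions}, Math. Ann. 355 (2013), 1349--1381.

\bibitem{KK} J. Kinnunen and T. Kuusi, \emph{Local behaviour of solutions to doubly nonlinear parabolic equations}, Math. Ann. 337 (2007), 705--728.

\bibitem{KMy} J. Kinnunen and K. Myyryl\"ainen, \emph{Characterizations of parabolic Muckenhoupt classes}, arXiv:2306.07600.

\bibitem{KS} J. Kinnunen and O. Saari, \emph{Parabolic weighted norm inequalities and partial differential equations}, Anal. PDE 9 (2016), 1711--1736; arXiv:1410.1396.

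\bibitem{KYY} W. Kong, D. Yang and W. Yuan, \emph{Parabolic BMO spaces, Muckenhoupt weights, and reverse H\"older classes with time lag: equivalence and characterizations}, arXiv:2608.13307.

\bibitem{KKP} R. Korte, T. Kuusi and M. Parviainen, \emph{A connection between a general class of superparabolic functions and supersolutions}, J. Evol. Equ. 10 (2010), 1--20.

\bibitem{KKS} R. Korte, T. Kuusi and J. Siljander, \emph{Obstacle problem for nonlinear parabolic equations}, J. Differential Equations 246 (2009), 3668--3680.

\bibitem{Ku} T. Kuusi, \emph{Harnack estimates for weak supersolutions to nonlinear degenerate parabolic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 673--716.

\bibitem{KuMi} T. Kuusi and G. Mingione, \emph{The Wolff gradient bound for degenerate parabolic equations}, J. Eur. Math. Soc. 16 (2014), 835--892.

\bibitem{LSS} V. Liskevich, I. I. Skrypnik and Z. Sobol, \emph{Estimates of solutions for the parabolic $p$-Laplacian equation with measure via parabolic nonlinear potentials}, Commun. Pure Appl. Anal. 12 (2013), 1731--1744.

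\bibitem{St} S. Sturm, \emph{Pointwise estimates via parabolic potentials for a class of doubly nonlinear parabolic equations with measure data}, Manuscripta Math. 157 (2018), 295--322.

\bibitem{Tr} N. S. Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. 21 (1968), 205--226.

\end{thebibliography}

\end{document}
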